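# On $\ell$-independence for the individual cohomology groups of varieties over number fields

Claude

*Autonomous unpublished manuscript*

2020 *Mathematics Subject Classification.* Primary: 14F20; Secondary: 11F80, 14C15.

**Abstract.** Let $X$ be an arbitrary variety over a number field, or over a finitely generated field of characteristic $0$. We prove that, at almost all primes, the characteristic polynomial of Frobenius on each $\ell$-adic cohomology group of $X$ has integer coefficients and does not depend on $\ell$. The same holds for all varieties of bounded degree over finite fields of large characteristic. Both results follow from the rationality and $\ell$-independence of Frobenius classes in the motivic Galois group of any motive in the sense of André. The proof relates $\ell$-adic traces to discriminants of vanishing cohomology, which we compute by spinor norms.

## 1 Introduction

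Let $K\subset\mathbb C$ be a field finitely generated over $\mathbb Q$, for instance a number field, and put $G_K=\operatorname{Gal}(\overline K/K)$. A *model* of $K$ is a normal integral scheme $S$ of finite type over $\mathbb Z$ with function field $K$. For a closed point $s\in S$, let $p(s)$ be its residue characteristic and $F_s\in G_K$ a geometric Frobenius element at $s$. A family $(V_\ell)$ of $\ell$-adic representations of $G_K$, indexed by all primes, is *compatible over $S$* if two conditions hold:

- each $V_\ell$ is unramified over $S[1/\ell]$;
- for every closed point $s$, the polynomial $\det(1-TF_s;V_\ell)$ lies in $\mathbb Q[T]$ and is the same for all $\ell\ne p(s)$.

We prove that the cohomology of every variety has this property in each degree separately.

**Theorem 1.1** (Theorem 5.1.2). *Let $X$ be a separated scheme of finite type over $K$. There is a model of $K$ over which the families $(H^i_c(X_{\overline K},\mathbb Q_\ell))$ and $(H^i(X_{\overline K},\mathbb Q_\ell))$ are compatible for every $i$. The characteristic polynomials lie in $\mathbb Z[T]$.*

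**Theorem 1.2** (Corollary 5.2.2). *Given $n,r,d$, there is $p_0$ with the following property. Let $X$ be a subscheme of $\mathbb A^n$ or $\mathbb P^n$ defined by $r$ equations of degree at most $d$ over a finite field of characteristic $p>p_0$. Then the characteristic polynomial of Frobenius on each $H^i_c$ and each $H^i$ of $X$ lies in $\mathbb Z[T]$ and is independent of $\ell\neq p$.*

Both are deduced from a statement about motives.

**Theorem 1.3** (Theorem 4.2.1). *Let $M$ be a motive over $K$ in the sense of André, $G$ its motivic Galois group, and $\rho_\ell\colon G_K\to G(\mathbb Q_\ell)$ the associated representations. There is a model $S$ such that, for every closed point $s\in S$ and every regular class function $f$ on $G$ defined over $\mathbb Q$, the number $f(\rho_\ell(F_s))$ is rational and independent of $\ell\ne p(s)$. In particular $(M_\ell)$ is compatible over $S$. If $K$ is a number field, the crystalline Frobenius at $s$ has the same characteristic polynomial.*

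For $X$ proper and smooth, Theorem 1.1 is due to Deligne [D1, D2]. Gabber proved the analogue for the intersection cohomology of proper varieties [Fu]. For general $X$, the trace formula controls the alternating product of the polynomials on $H^i_c$. Katz and Laumon [KL] showed that the degrees of the individual polynomials are independent of $\ell$ in large characteristic. The question about the polynomials themselves is discussed in [Ka] and [Ra], and the latter answers it for the parts of weight at most $1$.

Theorem 1.3 is the form, for André's motives and almost all primes, of a conjecture of Serre [Se, §12]. Results in this direction for abelian motives were obtained by Noot [No], Laskar [La], Commelin [Co], and Kisin and Zhou [KZ]; see also the recent proof of Milne's rationality conjecture [OA]. All of these depend on abelian varieties. In that case [KZ] is more precise than our theorem about the primes that must be excluded.

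The difficulty is the following. A weight-graded piece of $H^i_c$ is cut out of the cohomology of a smooth projective variety by a projector built from algebraic cycles and inverses of Lefschetz operators. This projector is not known to be algebraic, so the method of Katz and Messing [KM] does not apply. Its trace against Frobenius is a linear combination of numbers $\theta_\ell=\int z\cdot h^{-k}z$, where $z$ is a cycle in characteristic $p$ and $h$ is ample. We show that the $\theta_\ell$ are roots of one rational polynomial. We also show that, for a dense set of rational numbers $t$, the square class of $t-\theta_\ell$ is that of a rational number independent of $\ell$. These two facts force $\theta_\ell$ to be a rational constant.

The paper is arranged as follows. In §2 we compute the discriminant of vanishing cohomology. The use of Lefschetz pencils with Chebotarev's theorem goes back to [D2, 4.5], and Zassenhaus's formula has been applied to Frobenius elements before, for example in [Zy]; see also [EJ]. In §3 we realize $t-\theta_\ell$ as a ratio of two such discriminants and prove the rationality criterion. In §4 we verify its hypothesis for motives and obtain Theorem 1.3. In §5 we pass to arbitrary varieties.

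**Notation.** For nonzero elements of a field, $x\equiv y$ means that $x/y$ is a square. The Gram determinant of a nondegenerate symmetric bilinear space $V$ is written $\operatorname{disc}V$.

For $Y$ smooth and projective over $\overline{\mathbb F}_p$ and $\ell\ne p$, put $H^{2i}_\ell(Y)=H^{2i}(Y,\mathbb Q_\ell(i))$. We write $H^*_p(Y)$ for crystalline cohomology with coefficients in $W(\overline{\mathbb F}_p)[1/p]$. It is a Weil cohomology [GM], satisfies hard Lefschetz, and has the same Frobenius polynomials as $\ell$-adic cohomology [KM].

A family $(x_\ell)_{\ell\neq p}$ with $x_\ell\in\mathbb Q_\ell^\times$ is called *global* if there is $x\in\mathbb Q^\times$ with $x_\ell\equiv x$ for all $\ell\ne p$. We say that $x$ *represents* the family; it is unique up to squares. Products and quotients of global families are global.

**Convention on motives.** Motives are those of André [An], over $K$ and with rational coefficients. We use the following facts from [An, §§1, 2, 4].

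(M1) Motives form a semisimple neutral Tannakian category, which receives a functor from Chow motives. Every motive is a finite sum of direct summands of motives $h^i(X)(r)$, with $X$ connected, smooth and projective. The motivic Galois group $G$ of $M$ is a reductive, possibly disconnected, subgroup of $\mathrm{GL}(M_B)$, where $M_B$ is the Betti realization. The group $G_K$ acts on $M_\ell=M_B\otimes\mathbb Q_\ell$ through $G(\mathbb Q_\ell)$.

(M2) An endomorphism of $h^i(X)$ is a $\mathbb Q$-linear combination of classes $\mathrm{pr}_*(\alpha\cdot *\beta)$ on $X\times X$. Here $\mathrm{pr}\colon W=X\times X\times X'\to X\times X$ is the projection, $X'$ is smooth and projective, and $\alpha,\beta$ are algebraic classes on $W$ defined over $K$. If $n=\dim W$ and $h$ is the chosen ample class, the operator $*$ is $h^k$ on $H^{n-k}(W)$ and its inverse $h^{-k}$ on $H^{n+k}(W)$, for $k\geq0$.

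## 2 Discriminants of vanishing cohomology

In §2 and §3, $p$ is an odd prime and varieties are over $\overline{\mathbb F}_p$.

### 2.1 Spinor norms

**2.1.1.** Let $V$ be a nondegenerate symmetric bilinear space over a field $F$ of characteristic $0$. The spinor norm $\operatorname{sn}\colon \mathrm O(V)\to F^\times/F^{\times2}$ is the homomorphism sending the reflection $s_\delta$ to $\langle\delta,\delta\rangle$. Using an orthogonal basis, one finds $\operatorname{sn}(-1)\equiv\operatorname{disc}V$.

Zassenhaus's formula [Za] states that $\operatorname{sn}(g)\equiv\det\frac{1+g}2$ whenever $\det(1+g)\ne0$. In particular $\operatorname{sn}$ is locally constant for $F=\mathbb Q_\ell$. Applying the formula to $-g$, we obtain

$$\operatorname{disc}V\equiv\operatorname{sn}(g)\det\tfrac{1-g}{2}\qquad\text{if }\det(1-g)\neq0.\tag{1}$$

### 2.2 Vanishing cohomology

**2.2.1.** Let $Y$ be connected, smooth and projective of dimension $2m+1$, with $m\ge1$. Let $\mathcal L$ be a very ample line bundle and $\iota\colon X\hookrightarrow Y$ a smooth member of $|\mathcal L|$. By hard Lefschetz [D2, 4.1.1], the map $\iota_*\iota^*=c_1(\mathcal L)\colon H_\ell^{2m}(Y)\to H_\ell^{2m+2}(Y)$ is bijective. Hence there is an orthogonal decomposition into nondegenerate subspaces

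$$H_\ell^{2m}(X)=\iota^*H_\ell^{2m}(Y)\oplus V_\ell(X),\qquad V_\ell(X)=\ker\iota_*.$$

The projection onto the first summand is $\iota^*c_1(\mathcal L)^{-1}\iota_*$. This holds for $\ell=p$ as well.

**2.2.2 Proposition.** *Assume that some member of $|\mathcal L|$ has an ordinary double point. Then $(\operatorname{disc}V_\ell(X))_{\ell\ne p}$ is global.*

*Proof.* The smooth members of $|\mathcal L|$ form a connected variety, over which the spaces $V_\ell(X)$ form a lisse sheaf with a pairing. So we may replace $X$ by any other smooth member.

Since $p$ is odd, the assumption implies that $|\mathcal L|$ contains a Lefschetz pencil [SGA7, XVII, §3]. Descend $Y$, $\mathcal L$ and the pencil to a finite field $\mathbb F_q$, and let $U\subset\mathbb P^1$ be the locus of smooth members. We obtain representations $\pi_1(U)\to\mathrm O(V_\ell)$. By [D1, §§4–5] and [D2, §4.3], the vanishing cycles $\delta$ span $V_\ell$ and satisfy $\langle\delta,\delta\rangle=a$, where $a=(-1)^m2$. Moreover, the image of the geometric fundamental group is topologically generated by the reflections $s_\delta$.

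Fix one prime $\ell_0\neq p$ and a basis $\delta_1,\dots,\delta_r$ of $V_{\ell_0}$ consisting of vanishing cycles. The product $w=s_{\delta_1}\cdots s_{\delta_r}$ fixes no nonzero vector. Indeed, if $wx=x$, the linear independence of the $\delta_i$ gives successively $\langle x,\delta_r\rangle=0,\dots,\langle x,\delta_1\rangle=0$.

Therefore the elements of $\pi_1(U)$ that have even degree and no eigenvalue $1$ on $V_{\ell_0}$ form a nonempty open set, stable under conjugation. By Chebotarev's theorem, it contains the Frobenius $F_u$ of a closed point $u$ of even degree. The characteristic polynomial of $F_u$ on $V_\ell$ is the quotient of those on $H^{2m}_\ell(X_u)$ and $H^{2m}_\ell(Y)$. By [D1], it lies in $\mathbb Q[T]$ and is independent of $\ell$.

For an isometry $g$, write $\det g=(-1)^{\varepsilon(g)}$. The character $g\mapsto\operatorname{sn}(g)a^{\varepsilon(g)}$ is trivial on every $s_\delta$. On $\pi_1(U)$ it therefore factors through $\operatorname{Gal}(\overline{\mathbb F}_q/\mathbb F_q)$. Its square is trivial, so it kills $F_u$. Now (1) gives

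$$\operatorname{disc}V_\ell\equiv a^{\varepsilon(F_u)}\det\tfrac{1-F_u}{2}.\tag{2}$$

The right side is a nonzero rational number independent of $\ell$. ∎

**2.2.3 Lemma.** *If $c$ represents the family in Proposition 2.2.2, then $\operatorname{ord}_p\operatorname{disc}V_p(X)$ and $\operatorname{ord}_pc$ have the same parity.*

*Proof.* By integral Poincaré duality [Be], the image of integral crystalline cohomology in $H_p^{2m}(X)$ is a self-dual lattice. So the parity in question is that of $\operatorname{ord}_p\operatorname{disc}\iota^*H_p^{2m}(Y)$, which does not depend on $X$. Take $X=X_u$ as above.

For an isometry $g$, put $\nu(g)=\operatorname{ord}_p\operatorname{sn}(g)\in\mathbb Z/2$. Let $F_u$ act on crystalline cohomology with the Tate twist by $m$. By (1) and (2), it suffices to prove that $\nu(F_u)=0$ on $V_p(X)$. On $\iota^*H^{2m}_p(Y)$, the operator $F_u$ is the square of an isometry. It is thus enough to prove $\nu(F_u)=0$ on $H=H_p^{2m}(X)$.

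Let $\sigma$ be the Frobenius of $W(\overline{\mathbb F}_p)$. Choose an orthonormal basis of the self-dual lattice, and let $\sigma_0$ be the $\sigma$-linear map fixing it. Conjugation by $\sigma_0$ preserves $\nu$, so $\nu$ extends to a character of $\mathrm O(H)\rtimes\langle\sigma_0\rangle$ with $\nu(\sigma_0)=0$.

We have $F_u=\varphi^n\tau^{-1}$. Here $n=[k(u):\mathbb F_p]$, $\varphi$ is the crystalline Frobenius divided by $p^m$, and $\tau$ is the $\sigma^n$-linear map defined by the $k(u)$-structure of $X_u$. Since $n$ is even, $\nu(\varphi^n)=0$. The isometry $\tau\sigma_0^{-n}$ preserves the self-dual lattice, so it is a product of reflections in vectors of unit norm. Hence $\nu(\tau)=0$. ∎

## 3 $\ell$-independence for inverse Lefschetz pairings

### 3.1 A rationality criterion

**3.1.1.** Let $Y$ be connected, smooth and projective of dimension $n$, with an ample class $h$. Let $0\le k\le n$ with $n+k$ even, and let $z\in\mathrm{CH}^{(n+k)/2}(Y)_{\mathbb Q}$. For every prime $\ell$, including $p$, put

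$$\theta_\ell=\int_Y z\cdot h^{-k}z,$$

where $h^{-k}$ is the inverse of $h^k\colon H_\ell^{n-k}(Y)\to H_\ell^{n+k}(Y)$.

**3.1.2 Theorem.** *Assume that there is a nonzero $P\in\mathbb Q[T]$ with $P(\theta_\ell)=0$ for all $\ell\ne p$. Then there is $\theta\in\mathbb Q$ such that $\theta_\ell=\theta$ for all $\ell$, including $\ell=p$.*

**3.1.3.** We begin with some reductions. The case $k=0$ is clear. For $k\geq1$, let $\eta$ be the hyperplane class on $\mathbb P^{k-1}$ and put $y=h^{-k}z$. On $Y\times\mathbb P^{k-1}$ we have

$$(h+\eta)\sum_{i=0}^{k-1}(-\eta)^ih^{k-1-i}y=z,$$

so that $\int z\cdot(h+\eta)^{-1}z=(-1)^{k-1}\theta_\ell$. We may therefore assume $k=1$ and $n=2m+1$.

If $m=0$, then $\theta_\ell=(\deg z)^2/\deg h$. So assume $m\ge1$. After scaling, $h=c_1(\mathcal O(1))$ with $\mathcal O(1)$ very ample.

Finally, we may replace $z$ by $\lambda z+\mu h^{m+1}$ for any $\lambda\in\mathbb Q^\times$ and $\mu\in\mathbb Q$. This replaces $\theta_\ell$ by $\lambda^2\theta_\ell$ plus a rational number independent of $\ell$.

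### 3.2 Hypersurfaces containing a cycle

The first lemma is a variant of Kleiman's smoothing of cycles [Kl].

**3.2.1 Lemma.** *After a replacement as in (3.1.3), there is a nonzero polynomial $\gamma\in\mathbb Q[T]$ with the following property. For every $N\ge1$, there are pairwise disjoint, connected, smooth subvarieties $Z_1,\dots,Z_N$ of $Y$, each of class $z$, such that for all $i$ and all integers $d$,*

$$\int_{Z_i}\frac{c(N_{Z_i/Y})}{1+dh}=\gamma(d).$$

*Proof.* The Chern character is surjective after tensoring with $\mathbb Q$. So there are vector bundles $E_1,E_2$ and an integer $e\ge1$ with $\operatorname{ch}(E_1)-\operatorname{ch}(E_2)=ez$. Choose a surjection $\mathcal O(-a)^{r+1}\to E_2$ with kernel $E_3$, and put $E=(E_1\oplus E_3)(b)$. Then $E$ has rank $r+1$ and

$$\operatorname{ch}(E)=(r+1)\exp((b-a)h)+ez\exp(bh).$$

Let $\pi\colon Q\to Y$ be the bundle of one-dimensional quotients of $E$, and $\xi$ its tautological class. Take $b$ so large that $\xi$ is very ample, and put $g=r+m+1$. The class $\pi_*\xi^g$ is the complete symmetric function of degree $m+1$ in the Chern roots of $E$. By Newton's identities it equals $m!\,ez+\mu h^{m+1}$ for some $\mu\in\mathbb Q$. We replace $z$ by this class.

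Let $Z\subset Q$ be the intersection of $g$ general members of $|\xi|$. It is smooth and connected of dimension $m$. The subschemes of length $2$ contained in fibres of $\pi$ form a family of dimension at most $2m+1+2r$. Containing a given one imposes $2g=2m+2+2r$ independent conditions on the equations of $Z$. Hence $Z$ contains none, and $\pi|_Z$ is a closed immersion.

The same count, applied to pairs of points in a common fibre, shows that two general such intersections have disjoint images. Let $Z_1,\dots,Z_N$ be the images of $N$ general ones. The integral in the statement equals

$$\int_Q\frac{\xi^g(1+\xi)^g\,\pi^*c(T_Y)}{c(T_Q)\,(1+d\,\pi^*h)}.$$

This is a polynomial in $d$, independent of all choices of $Z_i$. Its coefficient of $d^m$ is $(-1)^m\int_{Z_i}h^m\ne0$. ∎

**3.2.2 Lemma.** *For every $N\ge1$ there is $d_0(N)$ with the following property. For $d\ge d_0(N)$ and $t=d\gamma(d)/N$, the family $(t-\theta_\ell)_{\ell\ne p}$ is global. If $c_t$ represents it, then $\operatorname{ord}_p(t-\theta_p)$ is finite and has the same parity as $\operatorname{ord}_pc_t$.*

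*Proof.* Put $Z=Z_1\sqcup\dots\sqcup Z_N$. Let $\widetilde Y$ be the blow-up of $Y$ along $Z$, with exceptional divisor $j\colon D\hookrightarrow\widetilde Y$. Fix a point $y\notin Z$. For $d$ large, the following hold:

- $\gamma(d)\ne0$;
- $\widetilde{\mathcal L}=\mathcal O(d)\otimes\mathcal O(-D)$ is very ample on $\widetilde Y$;
- $H^0(\widetilde Y,\widetilde{\mathcal L})=H^0(Y,I_Z(d))$ generates $N_{Z/Y}^\vee(d)$ and the $2$-jets at $y$.

In particular, both $|\mathcal O(d)|$ and $|\widetilde{\mathcal L}|$ have a member with an ordinary double point at $y$.

A general section of $I_Z(d)$ defines a smooth member $\widetilde X$ of $|\widetilde{\mathcal L}|$. Its image in $N_{Z/Y}^\vee(d)$ vanishes nowhere, since this bundle has rank $m+1>\dim Z$. So it also defines a smooth member $X\supset Z$ of $|\mathcal O(d)|$. The map $\rho\colon\widetilde X\to X$ is the blow-up along $Z$, and $\widetilde X$ meets $D$ transversally in the exceptional divisor $j'\colon D'\hookrightarrow\widetilde X$.

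We compare $V_\ell(X)$ and $V_\ell(\widetilde X)$, for any $\ell$ including $p$. Let $\zeta=-D|_D$. The blow-up formula gives

$$H_\ell^{2m}(\widetilde Y)=H_\ell^{2m}(Y)\oplus\bigoplus_{i=0}^{m-1}j_*\bigl(\zeta^iH_\ell^{2m-2-2i}(Z)\bigr),$$

$$H_\ell^{2m}(\widetilde X)=\rho^*H_\ell^{2m}(X)\oplus\bigoplus_{i=0}^{m-2}j'_*\bigl(\zeta^iH_\ell^{2m-2-2i}(Z)\bigr).$$

The last direct sum is $\ker\rho_*$, which is the orthogonal complement of $\rho^*H_\ell^{2m}(X)$.

Let $I$ be the image of $H_\ell^{2m}(\widetilde Y)$ in $H_\ell^{2m}(\widetilde X)$. By transversality, $j_*(\zeta^ix)$ restricts to $j'_*(\zeta^ix)$. Hence $I$ contains $\ker\rho_*$. The terms with $i=m-1$ show that $\rho_*I$ is spanned by the image of $H_\ell^{2m}(Y)$ and the classes $[Z_1],\dots,[Z_N]$.

Let $v_i$ be the projection of $[Z_i]$ to $V_\ell(X)$. Since $V_\ell(\widetilde X)=I^\perp$, the map $\rho^*$ identifies the orthogonal complement of $v_1,\dots,v_N$ in $V_\ell(X)$ isometrically with $V_\ell(\widetilde X)$. The two formulas above also give $\dim V_\ell(\widetilde X)=\dim V_\ell(X)-N$. So the $v_i$ are linearly independent, and since $V_\ell(\widetilde X)$ is nondegenerate,

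$$\operatorname{disc}V_\ell(X)\equiv\operatorname{disc}V_\ell(\widetilde X)\cdot\det(\langle v_i,v_{i'}\rangle).$$

On $X$, distinct $Z_i$ are disjoint, and $Z_i^2=\int_{Z_i}c_m(N_{Z_i/X})=\gamma(d)$. By (2.2.1), the projections of $[Z_i]$ and $[Z_{i'}]$ to the image of $H^{2m}_\ell(Y)$ have product $\theta_\ell/d$. Therefore $\langle v_i,v_{i'}\rangle=\gamma(d)\delta_{ii'}-\theta_\ell/d$, and

$$\det(\langle v_i,v_{i'}\rangle)=\gamma(d)^{N-1}\,\frac Nd\,(t-\theta_\ell).$$

Now apply Proposition 2.2.2 and Lemma 2.2.3 to $X\subset Y$ and to $\widetilde X\subset\widetilde Y$. ∎

### 3.3 Proof of the criterion

**3.3.1.** Let $\mathcal T$ be the set of numbers $d\gamma(d)/N$ with $N\ge1$ and $d\ge d_0(N)$. We claim that $\mathcal T$ is dense in $\prod_{\ell\in\Sigma}\mathbb Q_\ell$ for every finite set $\Sigma$ of primes, where $p\in\Sigma$ is allowed.

Take $\tau_\ell\in\mathbb Q_\ell^\times$ for $\ell\in\Sigma$. If $d_1$ is a high power of $\prod_{\ell\in\Sigma}\ell$, then $x=d_1\gamma(d_1)$ is nonzero and $x/\tau_\ell\in\mathbb Z_\ell$ for all $\ell\in\Sigma$. Choose $N\geq1$ close to $x/\tau_\ell$ in each $\mathbb Z_\ell$. Then choose $d\ge d_0(N)$ close to $d_1$ in each $\mathbb Z_\ell$. The number $d\gamma(d)/N$ approximates $(\tau_\ell)$, which proves the claim.

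By Lemma 3.2.2 and the lemma below, there is $\theta\in\mathbb Q$ with $\theta_\ell=\theta$ for all $\ell\ne p$. We may then take $c_t=t-\theta$. So $\operatorname{ord}_p(t-\theta_p)$ and $\operatorname{ord}_p(t-\theta)$ have the same parity for all $t\in\mathcal T$. If $\theta_p\ne\theta$, the first is constant for $t$ near $\theta$, while the second takes both parities. Hence $\theta_p=\theta$, and Theorem 3.1.2 follows.

**3.3.2 Lemma.** *For $\ell\neq p$, let $\theta_\ell\in\mathbb Q_\ell$ be a root of a fixed nonzero $P\in\mathbb Q[T]$. Let $\mathcal T\subset\mathbb Q$ be dense in every finite product of distinct fields $\mathbb Q_\ell$. Assume that $(t-\theta_\ell)$ is global for every $t\in\mathcal T$. Then all the $\theta_\ell$ are equal to one rational number.*

*Proof.* Let $\alpha_1,\dots,\alpha_r$ be the roots of $P$ and $E$ its splitting field. Remove the $\alpha_i$ from $\mathcal T$; this preserves density. Let $c_t$ represent $(t-\theta_\ell)$. We will use the following remark.

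$(*)$ If $x\ne y$ in $\mathbb Q_\ell$, then $(t-x)/(t-y)$ is a square on some nonempty open subset of $\mathbb Q_\ell$, and a nonsquare on another.

Put $\Gamma=\operatorname{Gal}(\overline{\mathbb Q}/E)$. Let $\Gamma_i$ be the closed subgroup fixing $\sqrt{c_t(t-\alpha_i)}$ for all $t\in\mathcal T$. We claim that $\Gamma=\bigcup_i\Gamma_i$.

Otherwise there are $\sigma\in\Gamma$ and $t_1,\dots,t_r\in\mathcal T$ such that $\sigma$ moves each $\sqrt{c_{t_i}(t_i-\alpha_i)}$. By Chebotarev's theorem, there is a place $\lambda$ of $E$, above some $\ell\ne p$, such that no $c_{t_i}(t_i-\alpha_i)$ is a square in $E_\lambda$. But $\theta_\ell$ equals one of the $\alpha_i$ in $E_\lambda$, which contradicts the choice of $c_{t_i}$.

It follows that some $\Gamma_i$ has positive Haar measure, and hence finite index. Put $\alpha=\alpha_i$. There is thus a finite Galois extension $E'/\mathbb Q$ containing $E$ in which all the elements $c_t(t-\alpha)$ are squares.

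Suppose that $\alpha$ has a conjugate $\alpha'\ne\alpha$. Then $(t-\alpha)/(t-\alpha')$ is a square in $E'$ for all $t\in\mathcal T$. This contradicts $(*)$ for a prime $\ell$ that splits completely in $E'$. So $\alpha\in\mathbb Q$.

The class $b_t$ of $c_t(t-\alpha)$ now lies in the finite group $B=(\mathbb Q^\times\cap E'^{\times2})/\mathbb Q^{\times2}$, and

$$\frac{t-\alpha}{t-\theta_\ell}\equiv b_t\quad\text{in }\mathbb Q_\ell.$$

Let $\Sigma$ be a finite set of primes with $\theta_\ell\ne\alpha$. By $(*)$ and density, we can prescribe arbitrarily the set of $\ell\in\Sigma$ at which the left side is a square. Hence $2^{\#\Sigma}\le\#B$.

Thus $\theta_\ell=\alpha$ for almost all $\ell$. Each $b_t$ is then a square in almost every $\mathbb Q_\ell$, so it is trivial. A last application of $(*)$ gives $\theta_\ell=\alpha$ for all $\ell\ne p$. ∎

## 4 $\ell$-independence for motives

### 4.1 Traces of motivated endomorphisms

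**4.1.1 Proposition.** *Let $X$ be connected, smooth and projective over $K$, and let $a$ be an endomorphism of $h^i(X)$. There is a model $S$ over which $X$ has good reduction and such that, for every closed point $s\in S$ and every $j\ge0$, the number*

$$\operatorname{Tr}\bigl(F_s^ja;H^i(X_{\overline K},\mathbb Q_\ell)\bigr)$$

*is rational and independent of $\ell\ne p(s)$.*

*If $K$ is a number field and $\#k(s)=p^e$, this number is also the trace of $\varphi^{ej}a$ on the module $D_{\mathrm{cris}}$ at $s$ of $H^i(X_{\overline K},\mathbb Q_p)$.*

*Proof.* Write $a$ as in (M2), using finitely many connected varieties $W$ and homogeneous classes $\alpha,\beta$. Each such class is a rational polynomial in Chern classes of vector bundles. Choose a model $S$, with $2$ invertible, over which $X$ and the $W$ extend to smooth projective schemes. Arrange also that these bundles extend and that the classes $h$ extend to relatively ample classes.

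Fix $s$, put $p=p(s)$, and choose a point $\bar s$ above $s$ in the normalization of $S$ in $\overline K$. This identifies the cohomology of the geometric generic fibres with that of the fibres at $\bar s$, for all $\ell\ne p$ at once. We take $F_s$ in the decomposition group of $\bar s$.

Let $G$ be the motivic Galois group of the sum of $h(X)$, the $h(W)$ and $\mathbb Q(1)$. By [D1], the characteristic polynomial of $\rho_\ell(F_s)$ in this faithful representation of $G$ lies in $\mathbb Q[T]$ and is independent of $\ell$.

Put $n_X=\dim X$. For $g\in G$, let $\psi(g)\in H^{2n_X}(X\times X)(n_X)$ be the transpose of the correspondence that acts as $g^j$ on $H^*(X)$. The map $\psi$ is a morphism of $\mathbb Q$-schemes from $G$ to the Betti cohomology group. It is equivariant for the action of $G$ on itself by conjugation. The class $\psi(\rho_\ell(F_s))$ is that of the graph of the $j$-th power of Frobenius on $X_{\bar s}$, or of its transpose, according to convention.

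By the Lefschetz trace formula, $\operatorname{Tr}(g^ja;H^i)=(-1)^i\int\psi(g)\cdot a$. So it suffices to treat each term

$$\int_W z(g)\cdot *\beta,\qquad z(g)=\alpha\cdot\mathrm{pr}^*\psi(g),$$

at $g=\rho_\ell(F_s)$. At this point $z(g)$ is the class of a cycle on $W_{\bar s}$ with rational coefficients that does not depend on $\ell$.

If $\deg\beta\le\dim W$, then $*\beta$ is algebraic and the term is an intersection number. Otherwise $\deg\beta=\dim W+k$ with $k>0$, and $*\beta=h^{-k}\beta$. For each connected component $W'$ of $W_{\overline K}$, put

$$f^\pm_{W'}(g)=\int_{W'}(z(g)\pm\beta)\cdot h^{-k}(z(g)\pm\beta).$$

The pairing $\int x\cdot h^{-k}y$ is symmetric, so our term equals $\frac14\sum_{W'}(f^+_{W'}-f^-_{W'})$.

Each $f^\pm_{W'}$ is a regular function on $G$ defined over $\mathbb Q$. The identity component $G^0$ fixes $\alpha$, $\beta$, $h$ and the idempotent of $W'$ in $H^0(W)$. It also respects cup products and trace maps. Hence $f^\pm_{W'}$ is invariant under conjugation by $G^0$.

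By Lemma 4.1.2 below, the numbers $f^\pm_{W'}(\rho_\ell(F_s))$, for $\ell\ne p$, are roots of one nonzero rational polynomial. They are the numbers $\theta_\ell$ of (3.1.1) for a cycle on the component of $W_{\bar s}$ corresponding to $W'$. Theorem 3.1.2 shows that they are rational and independent of $\ell$.

Finally, let $K$ be a number field. The crystalline comparison isomorphism is compatible with pull-backs, cup products and Chern classes [Ts]. It is therefore compatible with trace maps, push-forwards and $h^{-k}$. So $D_{\mathrm{cris}}(a)$ is given by the same formula (M2) in the crystalline cohomology of the special fibres. The last assertion follows from the case $\ell=p$ of Theorem 3.1.2. ∎

**4.1.2 Lemma.** *Let $G\subset\mathrm{GL}(V)$ be a reductive group over $\mathbb Q$, let $f\in\mathbb Q[G]$ be invariant under conjugation by $G^0$, and let $R\in\mathbb Q[T]$. There is a nonzero $P\in\mathbb Q[T]$ such that $P(f(g))=0$ for every point $g$ of $G$, over any field of characteristic $0$, with characteristic polynomial $R$.*

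*Proof.* Let $G_R\subset G$ be the closed subscheme of elements with characteristic polynomial $R$. It suffices to show that $G_R(\overline{\mathbb Q})$ is a finite union of $G^0$-orbits. For then $f$ takes finitely many values on it, and if $P$ vanishes at these values, $P(f)$ is nilpotent on $G_R$.

We use Richardson's argument [Ri]. Over $\overline{\mathbb Q}$, the matrices with characteristic polynomial $R$ form finitely many conjugacy classes $C$. Write $\mathfrak{gl}(V)=\mathfrak g\oplus\mathfrak m$ with $\mathfrak m$ stable under $G$. At $x\in C\cap G$, the tangent space of $C\cap G$, translated to the identity, lies in

$$(1-\operatorname{Ad}x)\mathfrak{gl}(V)\cap\mathfrak g=(1-\operatorname{Ad}x)\mathfrak g.$$

This is the tangent space of the $G^0$-orbit of $x$. So every orbit is open in $C\cap G$, and there are finitely many. ∎

### 4.2 Frobenius classes

**4.2.1 Theorem.** *Let $M$ be a motive over $K$ with motivic Galois group $G$. There is a model $S$ with the following properties.*

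1. *Each $\rho_\ell$ is unramified over $S[1/\ell]$.*
2. *For every closed point $s\in S$ and every $f\in\mathbb Q[G]^G$, the number $f(\rho_\ell(F_s))$ is rational and independent of $\ell\ne p(s)$. In particular $(M_\ell)$ is compatible over $S$.*
3. *If $K$ is a number field and $\#k(s)=p^e$, then $M_p$ is crystalline at $s$, and $\det(1-T\varphi^e;D_{\mathrm{cris}}(M_p))$ equals $\det(1-TF_s;M_\ell)$ for $\ell\neq p$.*

*Proof.* Assertion 1 holds over any model over which the varieties used to present $M$ in (M1) have good reduction.

The algebra $\mathbb Q[G]^G$ is finitely generated, and any two models share a dense open subset. So it suffices to prove assertion 2 for a single $f$. This function lies in the image of the equivariant map

$$\operatorname{End}(V)\to\mathbb Q[G],\qquad a\mapsto\bigl(g\mapsto\operatorname{Tr}(ga;V)\bigr),$$

for some representation $V$ of $G$. Since $G$ is reductive, $f$ comes from an element $a\in\operatorname{End}_G(V)$. By Tannakian duality, $V$ is the realization of a motive and $a$ is an endomorphism of that motive.

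Decompose this motive as in (M1). Only the diagonal blocks of $a$ contribute to the trace, and a Tate twist multiplies the trace by a power of $\#k(s)$. Assertion 2 now follows from Proposition 4.1.1.

For assertion 3, apply the same proposition, for all $j$, to the projectors that define the summands of $M$. ∎

**4.2.2 Remark.** Let $E\subset\operatorname{End}(M)$ be a number field. Taking $f(g)=\operatorname{Tr}(g^ja;M_B)$ for $a\in E$ shows that the $\lambda$-adic realizations of $M$ form an $E$-rational compatible system. For abelian motives, [Co] proves this after replacing each Frobenius by a power.

## 5 $\ell$-independence for arbitrary varieties

### 5.1 Finitely generated fields

**5.1.1.** Let $X$ be separated and of finite type over $K$. Write $H^i_?$ for either $H^i_c$ or $H^i$. We use two known results.

(a) Extend $X$ to a separated scheme $f\colon\mathcal X\to S$ of finite type over a model. After shrinking $S$ independently of $\ell$, all the sheaves $R^if_!\mathbb Q_\ell$ and $R^if_*\mathbb Q_\ell$ are lisse on $S[1/\ell]$ and commute with base change ([KL, §3], [Il]).

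(b) There is a bounded complex $M^\bullet$ of effective Chow motives over $K$, independent of $\ell$, with $G_K$-equivariant spectral sequences

$$E_1^{a,b}=H^b(M^a_{\overline K},\mathbb Q_\ell)\Longrightarrow H_?^{a+b}(X_{\overline K},\mathbb Q_\ell),$$

in which $d_1$ is induced by the differential of $M^\bullet$. The complex is the weight complex of [GS] or [GN]. The spectral sequence is that of [Bo, §§2.4, 6.5], for the $\ell$-adic realization of [Hu].

**5.1.2 Theorem.** *There is a model of $K$ over which $(H^i_?(X_{\overline K},\mathbb Q_\ell))$ is compatible for every $i$, with characteristic polynomials in $\mathbb Z[T]$. The same holds for every graded piece of the weight filtration.*

*Proof.* Choose a model as in (a), over which the varieties occurring in $M^\bullet$ have good reduction. By [D1], the Frobenius eigenvalues on $E_1^{a,b}$ are algebraic integers of weight $b$. So the spectral sequence degenerates at $E_2$, and $E_2^{a,b}=\operatorname{gr}^W_bH_?^{a+b}$.

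The category of motives is abelian. Let $N^{a,b}$ be the cohomology in degree $a$ of the complex $h^b(M^\bullet)$ in this category. Realization is exact, so $E_2^{a,b}=N_\ell^{a,b}$ for every $\ell$. Only finitely many $N^{a,b}$ are nonzero, and we apply Theorem 4.2.1 to each of them.

The polynomial on $H^i_?$ is the product of the polynomials on its graded pieces. All these polynomials have coefficients that are both rational and integral over $\mathbb Z$. ∎

### 5.2 Finite fields of large characteristic

**5.2.1 Theorem.** *Let $\mathcal X\to S$ be a separated morphism of schemes of finite type over $\mathbb Z$. There is $N\ge1$ with the following property. For every closed point $s\in S[1/N]$ and every $i$, the polynomial*

$$\det\bigl(1-TF_s;H_?^i(\mathcal X_{\bar s},\mathbb Q_\ell)\bigr)$$

*lies in $\mathbb Z[T]$ and is independent of $\ell\ne p(s)$.*

*Proof.* We use noetherian induction on $S$, which we may take to be reduced. If $S_{\mathbb Q}$ is empty, then $S[1/N]$ is empty for some $N$. Otherwise $S$ contains a nonempty open subscheme that is a model of a finitely generated field of characteristic $0$. By Theorem 5.1.2 and (a), the assertion holds at all closed points of a smaller nonempty open subscheme. Apply the induction hypothesis to its complement. ∎

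**5.2.2 Corollary.** *Theorem 1.2 holds.*

*Proof.* Apply Theorem 5.2.1 to the universal system of $r$ equations, with $S$ the affine space of their coefficients over $\mathbb Z$. In the projective case, do this for each of the finitely many choices of degrees. A scheme as in Theorem 1.2 is obtained from a closed fibre by a finite extension of the base field. Such an extension replaces Frobenius by a power. ∎

**5.2.3 Remark.** Characteristic $0$ is used twice: semisimplicity turns the terms $E_2^{a,b}$ into direct summands, and reductivity supplies the polynomial in Theorem 3.1.2. The argument gives no information at the excluded primes, nor for an arbitrary variety in a fixed characteristic.
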